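\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theo}{Theorem}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Mean-field percolation of averages: \\ the density of the longest path}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give the edges of the complete graph on $n$ vertices independent exponential weights of mean $n$. Aldous found that the longest path of average weight at most $\lambda$ has length of order $n$ precisely when $\lambda > 1/e$. We prove that this length, divided by $n$, converges for every $\lambda$. As $\lambda \downarrow 1/e$, the limit is asymptotic to a constant multiple of $L^3 e^{-L}$, where $L = \pi/\sqrt{2(e\lambda-1)}$, and we identify the constant. This sharpens bounds of Ding and Goswami (2015), and gives a rigorous form of a cavity calculation of Aldous (2005).
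\end{abstract}

\section{Introduction}

\subsection{Main results}

Let the edges of the complete graph $K_n$ carry independent weights $\xi_e$, exponentially distributed with mean $n$. For a set of edges $H$, write $|H|$ for its size and $w(H)$ for its total weight. Paths are always self-avoiding. For $\lambda>0$, let
$$D_n(\lambda) = \max\{|H| : H \mbox{ is a path and } w(H) \le \lambda |H|\}.$$
The study of $D_n(\lambda)$, known as percolation of averages, goes back to Aldous \cite{ald98, ald05}, who located the transition from sublinear to linear length at $\lambda = 1/e$. In \cite{ald05} he used the nonrigorous cavity method to predict that $D_n(\lambda)/n$ has a limit $\delta(\lambda)$, and asked how this limit vanishes at the critical point. His numerical results suggested the power law $(\lambda - 1/e)^3$.

Ding \cite{ding} showed that the critical window has width of order $(\log n)^{-2}$, and that $D_n$ is of order $(\log n)^3$ near its centre. The related problem of the cycle of minimum average weight was studied by Mathieu and Wilson \cite{mw} and by Ding, Sun, and Wilson \cite{dsw}. For fixed $\lambda>1/e$, the best bounds we know of are due to Ding and Goswami \cite{dg}. They ruled out a power law by proving that there are constants $K_1, K_2>0$ such that, for small $\eta>0$,
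\begin{equation}\label{DG}
e^{-K_1/\sqrt{\eta}} \le D_n(1/e + \eta)/n \le e^{-K_2/\sqrt{\eta}}
\end{equation}
with probability tending to one.

Theorem \ref{main} below shows that $\delta(\lambda)$ exists and gives its asymptotic equivalent. To state it, set
\begin{equation}\label{Ldef}
L(\lambda) = \frac{\pi}{\sqrt{2(e\lambda - 1)}}.
\end{equation}
We will see in Lemma \ref{wave} that there is exactly one pair, made of a function $\Psi: \R \to (0,\infty)$ and a number $A>0$, such that
\begin{equation}\label{waveeq}
\Psi(x) = \frac1e \int_{x-1}^\infty \big(1 - e^{-\Psi(y)}\big) \, dy \quad \mbox{for all } x, \qquad \lim_{x \to \infty} \big( e^x \Psi(x) - Ax \big) = 0.
\end{equation}
The function $e^{-\Psi}$ is the critical travelling wave of a branching random walk with Poisson displacements.

\begin{Theo}\label{main}
For every $\lambda > 0$, the ratio $D_n(\lambda)/n$ converges in probability to a constant $\delta(\lambda)$, which is positive if and only if $\lambda > 1/e$. As $\lambda \downarrow 1/e$,
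\begin{equation}\label{maineq}
\delta(\lambda) \sim \frac{e^{2/3} A^2}{4 \pi^2} \, L(\lambda)^3 e^{-L(\lambda)}.
\end{equation}
In particular, $\delta(1/e + \eta)$ is asymptotic to a constant multiple of $\eta^{-3/2} \exp(-\pi/\sqrt{2 e \eta})$ as $\eta \downarrow 0$.
\end{Theo}

Thus the two constants in (\ref{DG}) merge into $\pi/\sqrt{2e}$, and the polynomial and constant factors are determined as well. Note that $n \to \infty$ before $\lambda \downarrow 1/e$. Putting $L = \log n$ formally in (\ref{maineq}) gives a path of length of order $(\log n)^3$, in agreement with \cite{ding, dsw}, but we prove nothing about $\lambda$ depending on $n$.

We deduce Theorem \ref{main} from a result that covers the whole supercritical phase. For $t>0$, consider nonincreasing functions $F: \R \to [0,1]$, integrable at $+\infty$ and not identically zero, for which
\begin{equation}\label{Lam}
\Lambda(x) = t \int_{x-1}^\infty F(y) \, dy
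\end{equation}
satisfies, for $x \ge 0$,
\begin{equation}\label{cav}
F(x) = \Lambda(x) e^{-\Lambda(-x)}, \qquad F(-x) = (1 + \Lambda(x)) e^{-\Lambda(x)} - e^{-\Lambda(-x)}.
\end{equation}
This is the cavity equation of the problem, written for a tail distribution function. To a solution we attach the number
\begin{equation}\label{rho}
\rho = \frac{t}{2} \int_{-\infty}^\infty F(y) F(-1-y) \, dy.
\end{equation}
For $0<\theta<1$, let $W_n(\theta)$ be the least weight of a path with $\lceil \theta n \rceil$ edges.

\begin{Theo}\label{cost}
There is a convex function $\Phi$ on $\R$, vanishing on $(-\infty, 1/e]$, such that for every $\theta \in (0,1)$,
$$\frac{W_n(\theta)}{n} \to c(\theta) := \sup_{t \in \R} \big( t\theta - \Phi(t) \big)$$
in probability. For every $t > 1/e$, equations (\ref{Lam}) and (\ref{cav}) have a solution for which $\rho$ is a subgradient of $\Phi$ at $t$.
\end{Theo}

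We will also show that $\delta(\lambda) = \inf_{t > \lambda} \Phi(t)/(t - \lambda)$. We do not prove that the solution of (\ref{Lam}) and (\ref{cav}) is unique, and we do not need this. We know no closed form for $A$.

Our strategy for (\ref{maineq}) comes from the work of Berestycki, Berestycki, and Schweinsberg \cite{bbs} on critical branching Brownian motion with absorption, which builds on Kesten \cite{kesten}. They confine the process to a strip whose upper edge is placed, to within a bounded distance, at the level from which a single particle can survive. Inside the strip the density is an exponential times a sine, and the two edges contribute only constant factors. Here the strip appears in (\ref{cav}). Where $\Lambda(x)$ and $\Lambda(-x)$ are both small, $F \approx \Lambda$, and (\ref{Lam}) is the linear equation for the density of a branching random walk. This fails on the left because a path can use only one of the good continuations at a vertex. It fails on the right because a very good continuation is claimed by a competing path. These two effects act as the edges of a strip of width about $L$. The position of the upper edge is now part of the unknown, and a conservation law locates it to within $o(1)$. No result of \cite{bbs} is used.

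Several other ideas are borrowed. The sine profile for a front with a cutoff is due to Brunet and Derrida \cite{bd}. Semerjian, Sicuro, and Zdeborov\'a \cite{ssz} connected a cavity equation to branching random walk in order to predict a singularity of this type for planted matchings; see also \cite{dwxy}. Relaxing a degree constraint by a penalty is a device of W\"astlund \cite{was12}, and Shkrob \cite{shk} uses a similar scheme at positive temperature for the assignment problem. Our conservation law is a delayed version of the one for the mean-field travelling salesman problem \cite{was10, was12}. The recursion for cycles appears in \cite{ms}. It is not monotone, unlike the recursion for matchings, but we show that the contraction argument of \cite{bgknt} extends to it.

\subsection{Organization of the paper}

Section \ref{gensec} relates unions of paths and cycles in $K_n$ to the cavity equation. Section \ref{critsec} analyses this equation as $t \downarrow 1/e$. Section \ref{proofsec} contains the proofs of Theorems \ref{cost} and \ref{main}. The letter $C$ stands for a positive constant that need not be the same at each occurrence, and ``with high probability'' refers to the limit $n \to \infty$.

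\section{Unions of paths and cycles}\label{gensec}

Call a set of edges $H$ \emph{admissible} if every vertex has degree at most two in $H$, and let $d(H)$ be the number of vertices of degree one. For $M > 0$ and $t \in \R$, let
$$\Phi_{n,M}(t) = \max_{H \text{ admissible}} \big\{ t|H| - w(H) - M d(H) \big\}.$$
This is convex in $t$, nonincreasing in $M$, and lies in $[0, t^+ n]$. If $H$ attains the maximum, then $|H|$ is a subgradient of $\Phi_{n,M}$ at $t$, and
\begin{equation}\label{maxprop}
w(H) + M d(H) \le t^+ n, \qquad \xi_e \le t + 2M \mbox{ for all } e \in H.
\end{equation}
The last bound holds because deleting an edge increases $d(H)$ by at most two.

For $1<m<\infty$, a \emph{solution at level $m$} is a nonincreasing function $F$, equal to $1$ on $(-\infty,-m)$ and to $0$ on $[m, \infty)$, such that (\ref{cav}) holds for $0 \le x < m$, with $\Lambda$ given by (\ref{Lam}). The solutions described in the introduction are said to be at level $\infty$. At every level, $\rho$ is defined by (\ref{rho}).

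\subsection{A finite penalty}

\begin{Lemma}\label{contract}
Let $0 < \mu \le 1$. For $r_1, \dots, r_k \ge 0$, put $S = \sum_i r_i$, $S_2 = \sum_{i<j} r_i r_j$, and
\begin{equation}\label{rec}
Y = \frac{\mu + S}{1 + \mu S + S_2}.
\end{equation}
Then $\mu/(1+S) \le Y \le 1/\mu$, and
$$\sum_{i=1}^k \bigg| r_i \frac{\partial \log Y}{\partial r_i} \bigg| \le 1 - \frac{\mu}{2(1+S)}.$$
\end{Lemma}

\begin{proof}
The bounds on $Y$ follow from $0 \le S_2 \le S^2/2$. Let $Q = (\mu+S)(1 + \mu S + S_2)$. Differentiating gives
$$Q \, \frac{\partial \log Y}{\partial r_i} = 1 - \mu^2 - \mu (S - r_i) - \big( S(S - r_i) - S_2 \big),$$
and the last bracket is nonnegative. Since $\sum_i r_i (S - r_i) = 2 S_2$, the sum in the lemma is at most $Q^{-1}$ times
$$S + \mu^2 S + 2 \mu S_2 + S S_2 = Q - \mu(1 + S^2 - S_2) \le Q - \mu(1 + S^2/2).$$
Finally, $Q \le (1+S)(1 + S + S^2/2) \le 2(1+S)(1 + S^2/2)$.
\end{proof}

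\begin{Prop}\label{finiteM}
For all $M>0$ and $t \in \R$, the ratio $\Phi_{n,M}(t)/n$ converges in probability to a constant $\Phi_M(t)$. If $0<t<M$, there is a solution at level $M/t$ for which $\rho$ is a subgradient of $\Phi_M$ at $t$.
\end{Prop}

\begin{proof}
Deleting a vertex changes $\Phi_{n,M}(t)$ by at most $2t^+ + 2M$. By Azuma's inequality for the vertex exposure martingale, it suffices to prove convergence of the mean.

Fix $T>0$, and consider $t < T$. Let $K = T + 2M$, and let $G$ be the graph formed by the edges of weight at most $K$. For $\beta > 0$, put $\mu = e^{-\beta M}$ and $x_e = e^{\beta(t - \xi_e)}$. Consider the Gibbs measure on admissible subsets of $G$ with partition function
$$Z = \sum_H \mu^{d(H)} \prod_{e \in H} x_e,$$
and let $\psi_n(t) = (\beta n)^{-1} \E[\log Z]$. The function $\psi_n$ is convex, and $n \psi_n'(t)$ is the mean of $|H|$. Because $G$ has at most $Kn/2$ edges on average, (\ref{maxprop}) gives
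\begin{equation}\label{zeroT}
0 \le \psi_n(t) - \E[\Phi_{n,M}(t)]/n \le K/\beta.
\end{equation}

We first let $n \to \infty$. In a finite rooted tree, attach an extra edge with $x_e = 1$ to the root, and let $Y$ be the ratio of the partition functions with this edge present and absent. No degree factor is counted at the other end of the extra edge. Then $Y$ is given by (\ref{rec}) with $r_i = x_i Y_i$, where $x_i$ and $Y_i$ belong to the $i$th child of the root.

Now take a Galton--Watson tree with Poisson($K$) offspring and independent edge weights uniform on $[0,K]$. Start the recursion from arbitrary values in $[0, 1/\mu]$ in generation $k$. Let $\Delta_j$ be the largest number of children of a vertex in generation $j$. We have $\P(\Delta_j > j) \le K^j \P(\mbox{Poisson}(K) > j)$, which is summable, so almost surely $\Delta_j \le j$ for all large $j$. In generation $j$ we have $S \le \Delta_j e^{\beta T}/\mu$. Compare two choices of starting values. By Lemma \ref{contract}, the values of $\log Y$ in generation $k-1$ differ by at most $C \log(2 + \Delta_{k-1})$. By the same lemma and the mean value theorem in the variables $\log r_i$, passing from generation $j+1$ to generation $j$ multiplies the largest difference by at most $1 - 1/(C(1 + \Delta_j))$. Here $C$ depends on $\beta$, $M$, and $T$. The product of these factors is at most a negative power of $k$ for large $k$. Hence the value at the root converges almost surely, uniformly in the starting values, to a limit $Y$. The limits at the children are independent copies of $Y$, and (\ref{rec}) holds.

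Given that an edge belongs to $G$, its weighted neighbourhood of radius $k$ converges in total variation to the first $k$ generations of two independent such trees, joined by an edge of uniform weight. Condition the Gibbs measure on the edges outside this neighbourhood. This amounts to starting the recursion from $\mu$, $1/\mu$, or $0$ at each vertex of generation $k$, according as its degree outside is $0$, $1$, or $2$. It follows that
\begin{equation}\label{rhobeta}
\lim_{n \to \infty} \psi_n'(t) = \rho_\beta(t) := \frac12 \int_0^K \E \bigg[ \frac{e^{\beta(t - \xi)} Y Y'}{1 + e^{\beta(t - \xi)} Y Y'} \bigg] d\xi,
\end{equation}
where $Y'$ is an independent copy of $Y$. Also $0 \le \psi_n' \le 1$, and $0 \le \psi_n(t) \le K e^{\beta t}/\beta$ because $1 \le Z \le \prod_e (1 + x_e)$. Therefore $\psi_n$ converges on $(-\infty, T)$, and $\rho_\beta(t)$ is a subgradient of the limit. As $\beta$ is arbitrary, (\ref{zeroT}) shows that $\E[\Phi_{n,M}(t)]/n$ converges.

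We next let $\beta \to \infty$, with $0<t<M$ fixed. By Lemma \ref{contract}, the variables $\beta^{-1} \log Y$ are tight. Let $X$ be a subsequential limit in law. Let $R_1 \ge R_2 \ge \cdots$ be the numbers $t - \xi_i + X_i$ in decreasing order, where the $\xi_i$ form a Poisson process of rate one on $[0,K]$ and the $X_i$ are independent copies of $X$. Missing terms are set equal to $-\infty$. Passing to the limit in (\ref{rec}), we find that $X$ has the law of
$$\max\{-M, R_1\} - \max\{0, R_1 - M, R_1 + R_2\} = \min \big\{ R_1 \vee (-M), \, -(R_2 \vee (-M)) \big\}.$$
In particular $|X| \le M$. Let $F(x) = \P(X > tx)$. For $|x| < M/t$, we have $F(x) = \P(R_1 > tx, \, R_2 < -tx)$. Moreover, the $R_i$ form a Poisson process whose mean number of points above $tx$ is $\E[(t + X - tx)^+] = \Lambda(x)$; the cutoff $K$ plays no role because $K \ge t + 2M$. For $x \ge 0$, the event defining $F(x)$ says that exactly one point exceeds $-tx$ and that this point exceeds $tx$. The event defining $F(-x)$ says that at most one point exceeds $tx$ and that at least one exceeds $-tx$. These two descriptions give (\ref{cav}). Finally, along the subsequence, (\ref{rhobeta}) converges to $\frac12 \E[(t + X + X')^+] = \rho$. By (\ref{zeroT}), this is a subgradient of $\Phi_M$ at $t$.
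\end{proof}

\subsection{Two properties of solutions}

The iteration in the next lemma is classical in the oscillation theory of delay equations \cite{gl}.

\begin{Lemma}\label{ratio}
Let $F$ be a solution at level $m \in (1,\infty]$. For $|x| < m$, we have $\Lambda(x) > 0$ and
\begin{equation}\label{FL}
\Lambda(x) e^{-\Lambda(-|x|)} \le F(x) \le \Lambda(x).
\end{equation}
Suppose that $1 \le r < m$ and $\Lambda(-r) \le \kappa$. Put $t' = t e^{-\kappa}$, $\gamma_0 = 0$, and $\gamma_{k+1} = t' e^{\gamma_k}$. Then $e^{\gamma_k x} \Lambda(x)$ is nonincreasing on $[-r+k, r]$, and $e^{\gamma_k/2} \le 2/t'$ whenever $k + 1 \le 2r$.
\end{Lemma}

\begin{proof}
The bounds (\ref{FL}) follow from (\ref{cav}), because $\Lambda$ is nonincreasing and $(1+v)e^{-v}$ decreases from $1$ on $[0,\infty)$. The function $\Lambda$ is positive near $-m$. If $\Lambda(x) > 0$ and $|x| < m$, then $F(x) > 0$, so $\Lambda$ is positive on $(-\infty, x+1)$. This proves positivity.

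By (\ref{FL}), we have $F \ge e^{-\kappa} \Lambda$ on $[-r,r]$. If the monotonicity claim holds for $k$, then for $x \in [-r+k+1, r]$,
$$-\Lambda'(x) = t F(x-1) \ge t' \Lambda(x-1) \ge t' e^{\gamma_k} \Lambda(x),$$
which is the claim for $k+1$. For the last assertion, use
$$\Lambda(r) \ge \frac t2 F(r - 1/2) \ge \frac{t'}{2} \Lambda(r - 1/2) \ge \frac{t'}{2} e^{\gamma_k/2} \Lambda(r). \qedhere$$
\end{proof}

\begin{Lemma}\label{conserve}
Every solution at level $m \in (1,\infty]$ satisfies
\begin{equation}\label{cons}
2 - 2(1 + \Lambda(0)) e^{-\Lambda(0)} \le t \int_{-1}^0 F(y) F(-1-y) \, dy,
\end{equation}
with equality if $m = \infty$.
\end{Lemma}

\begin{proof}
For $x \ge 0$, let
$$J(x) = 2 - (2 + \Lambda(x)) e^{-\Lambda(x)} - \Lambda(x) e^{-\Lambda(-x)} - t \int_{x-1}^x F(y) F(-1-y) \, dy.$$
We must determine the sign of $J(0)$. By (\ref{cav}), the derivative of the terms outside the integral is, for almost every $x \in (0,m)$,
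$$F(-x) \Lambda'(x) - F(x) \Lambda'(-x) = -t F(-x) F(x-1) + t F(x) F(-x-1).$$
This cancels the derivative of the last term, so $J$ is constant on $[0,m)$. If $m = \infty$, then $J(x) \to 0$ as $x \to \infty$. If $m < \infty$, then $t \int_{m-1}^m F(y)F(-1-y) \, dy = \Lambda(m)$. Since $2 - (2+v) e^{-v} \le v$ for $v \ge 0$, we get $J(m) \le 0$.
\end{proof}

\subsection{Removing the penalty}

Define $\Phi(t) = \lim_{M \to \infty} \Phi_M(t)$. The limit exists by monotonicity. It is convex, with slopes in $[0,1]$, and $0 \le \Phi(t) \le t^+$.

\begin{Prop}\label{infiniteM}
For every $t > 1/e$, there is a solution at level $\infty$ for which $\rho$ is a subgradient of $\Phi$ at $t$.
\end{Prop}

\begin{proof}
Let $F_m$ be the solution given by Proposition \ref{finiteM} with $M = tm$, and define $\Lambda_m$ and $\rho_m$ accordingly. Constants here may depend on $t$ but not on $m$. The functions $\Lambda_m$ are $t$-Lipschitz. The right-hand side of (\ref{cons}) is at most $t F_m(-1)^2 \le t (1 + \Lambda_m(1))^2 e^{-2\Lambda_m(1)}$. If $\Lambda_m(0)$ tended to infinity along a subsequence, this would tend to $0$, while the left-hand side would tend to $2$. Hence $\Lambda_m(0) \le C$.

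Choose $\kappa>0$ with $t' = te^{-\kappa} > 1/e$. In Lemma \ref{ratio} we then have $\gamma_1>0$ and $\gamma_{k+1} \ge e t' \gamma_k$, so $\gamma_k \to \infty$. Consequently there is an $r$ such that $\Lambda_m(-r) > \kappa$ for all $m > r$. Since also $\Lambda_m(-r) \le C$, (\ref{FL}) gives $F_m(-r) \ge 1/C$. For $y \ge r$, it follows from (\ref{Lam}) that $\Lambda_m(-y) \ge (y - r)/C$, and then from (\ref{cav}) that
\begin{equation}\label{dom}
F_m(y) \le C e^{-(y-r)/C}.
\end{equation}
Along a subsequence, $\Lambda_m$ converges locally uniformly. By (\ref{cav}), $F_m$ then converges pointwise to a function $F$, with $F(-r) > 0$. The bound (\ref{dom}) allows us to pass to the limit in (\ref{Lam}) and (\ref{rho}). Thus $F$ is a solution at level $\infty$ and $\rho_m \to \rho$. As $\Phi_M \to \Phi$ pointwise, $\rho$ is a subgradient of $\Phi$ at $t$.
\end{proof}

\section{The case $t \downarrow 1/e$}\label{critsec}

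In this section $t \downarrow 1/e$ along a sequence. For each $t$ we are given a solution $F$ at level $\infty$, and we assume that $\rho \to 0$. This assumption will be verified in Section \ref{proofsec} for the solutions of Proposition \ref{infiniteM}. Constants do not depend on $t$, and statements are meant for $t$ sufficiently far along the sequence.

The function $b \mapsto (b/\sin b) e^{-b \cot b}$ increases on $(0,\pi)$ from $1/e$ to $\infty$. Define $\omega \in (0,\pi)$, $\alpha$, and $z$ by
$$t = \frac{\omega}{\sin \omega} e^{-\omega \cot \omega}, \qquad \alpha = \omega \cot \omega, \qquad z = \alpha + i \omega,$$
so that $z = te^z$. Taylor expansion gives $\log(et) = \omega^2/2 + O(\omega^4)$, and therefore
\begin{equation}\label{omega}
\frac{\pi}{\omega} = L(t) + O(\omega), \qquad \alpha = 1 - \frac{\omega^2}{3} + O(\omega^4), \qquad \frac{z}{1-z} = \frac{i}{\omega} \big(1 + O(\omega)\big).
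\end{equation}

\subsection{The linear equation}

Let $N = \Lambda - F$. By (\ref{FL}),
\begin{equation}\label{Nbd}
0 \le N(x) \le \Lambda(x) \min\{1, \Lambda(-|x|)\}.
\end{equation}
Let $P(x) = 2 \Re \big( z e^{-i \omega x}/(1-z) \big)$. By (\ref{omega}), $|P(x)| \le C(1 + |x|)$.

\begin{Lemma}\label{green}
For all $x \in \R$,
$$\Lambda(x) = \int_{-\infty}^{x-1} \Big( e^{-\alpha(x-y)} P(x-y) + O\big(e^{-2(x-y)}\big) \Big) N(y) \, dy,$$
where the implied constant is absolute.
\end{Lemma}

\begin{proof}
Let $\mathcal{E}$ be the fundamental solution of the delay equation, so that $\mathcal{E} = 0$ on $(-\infty,0)$, $\mathcal{E}(0) = 1$, and $\mathcal{E}'(x) = -t \mathcal{E}(x-1)$ for $x>0$. Its Laplace transform is $1/(p + te^{-p})$.

Suppose that $1/e \le t \le 2/5$, and that $p = -\zeta$ is a pole with $\Re \zeta \le 2$. Then $\zeta = te^{\zeta}$, so $|\zeta| \le te^2 < \pi$. If $\zeta$ is real, then $t = 1/e$ and $\zeta = 1$. Otherwise its imaginary part $b$ satisfies $\Re \zeta = b \cot b$ and $t = (b/\sin b) e^{-b \cot b}$, so $\zeta$ is $z$ or $\bar z$. In particular, by compactness, $|p + te^{-p}| \ge (1 + |p|)/C$ on the line $\Re p = -2$, uniformly in $t$. Move the contour of the inversion integral to this line. There the transform equals $1/p + O(|p|^{-2})$, and the term $1/p$ contributes nothing when $x>0$. Collecting the two residues, we obtain, for $t>1/e$,
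$$\mathcal{E}(x) = 2 \Re \frac{e^{-zx}}{1-z} + O(e^{-2x}), \qquad x > 0.$$

By (\ref{Lam}), $\Lambda'(x) + t \Lambda(x-1) = t N(x-1)$. The variation of constants formula gives, for $x > x_0$,
$$\Lambda(x) = \mathcal{E}(x - x_0) \Lambda(x_0) - t \int_{x_0 - 1}^{x_0} \mathcal{E}(x-y-1) \Lambda(y) \, dy + t \int_{x_0-1}^{x-1} \mathcal{E}(x-y-1) N(y) \, dy.$$
As $x_0 \to -\infty$, the first two terms vanish, because $\mathcal{E}$ decays exponentially and $\Lambda$ grows at most linearly. The lemma follows, using $te^z = z$.
\end{proof}

\subsection{The profile in the strip}

The function $\Lambda$ decreases continuously from $\infty$ to $0$. Let $\kappa = 1/50$, and define $s$ by $\Lambda(-s) = \kappa$. Our strip is $[-s,s]$.

\begin{Lemma}\label{crude}
We have $s \to \infty$, and $\Lambda(x) \le C e^{-3(x+s)/4}$ for $|x| \le s$.
\end{Lemma}

\begin{proof}
The right-hand side of (\ref{cons}) is at most $2\rho$, so $\Lambda(0) \to 0$. Suppose that $\Lambda(x) \to 0$ for some fixed $x \le 0$. Then $F(x - 1/2) \le 2\Lambda(x)/t \to 0$. Since $\Lambda(1/2 - x) \le \Lambda(0) \to 0$, the second equation in (\ref{cav}) gives $\Lambda(x - 1/2) \to 0$. By induction, $\Lambda(x) \to 0$ for every fixed $x$, so $s \to \infty$.

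Now apply Lemma \ref{ratio} with $r = s$. We have $t' \ge e^{-1-\kappa} > \frac34 e^{-3/4}$, so $t' e^\gamma - \gamma$ is bounded below by a positive constant on $[0,3/4]$. Hence $\gamma_k \ge 3/4$ for some bounded $k$, which gives the bound.
\end{proof}

Let $u(x) = e^{\alpha(x+s)} \Lambda(x)$.

\begin{Prop}\label{sine}
There are numbers $a$ and $\sigma$, with $1/C \le a \le C$ and $|\sigma - s| \le C$, such that the function
$$v(x) = \frac{a}{\omega} \sin \big( \omega(x + \sigma) \big)$$
satisfies, for $|x| \le s$,
\begin{equation}\label{uS}
|u(x) - v(x)| \le C e^{-(x+s)/2} + C s e^{-3(s-x)/4} {\bf 1}_{\{x > 0\}}.
\end{equation}
Moreover, $u(x) \le Cs$ for $|x| \le s$.
\end{Prop}

\begin{proof}
Let $\nu(y) = e^{\alpha(y+s)} N(y)$. For $y \le -s$ we have $N(y) \le \kappa + t|y+s|$, and for $-s \le y \le 0$ we have $N(y) \le \Lambda(y)^2$. Together with (\ref{Nbd}) and Lemma \ref{crude}, this gives
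\begin{equation}\label{nubd}
\nu(y) \le C e^{-|y+s|/2} \quad (y \le 0), \qquad \nu(y) \le C u(y) e^{-3(s-y)/4} \quad (0 \le y \le s).
\end{equation}
For $y \le -s$, (\ref{cav}) gives $N(y) \ge \Lambda(y) - 1 + e^{-\Lambda(y)} \ge \kappa - 1 + e^{-\kappa}$. Thus $\int_{-\infty}^0 \nu$ lies between two positive constants. Define
$$v(x) = \int_{-\infty}^0 P(x-y) \nu(y) \, dy = 2 \Re \bigg( e^{-i\omega(x+s)} \frac{z}{1-z} \int_{-\infty}^0 e^{i \omega(y+s)} \nu(y) \, dy \bigg).$$
By (\ref{omega}) and (\ref{nubd}), the coefficient of $e^{-i\omega(x+s)}$ is $(i/\omega)\big( \int_{-\infty}^0 \nu + O(\omega) \big)$. Therefore $v$ has the stated form. In particular, $|v(x)| \le Cs$ for $|x| \le s$.

Lemma \ref{green} says that
$$u(x) = \int_{-\infty}^{x-1} \Big( P(x-y) + O\big(e^{-(x-y)}\big) \Big) \nu(y) \, dy.$$
Let $|x| \le s$. By the first bound in (\ref{nubd}), the contribution of the error term from $y \le 0$ is $O(e^{-(x+s)/2})$. So is the part of the integral defining $v(x)$ over $y > x-1$. By the second bound, the contribution from $y>0$ is at most $C e^{-3(s-x)/4} \sup_{[0,x]} u$. Hence
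\begin{equation}\label{uS0}
|u(x) - v(x)| \le C e^{-(x+s)/2} + C e^{-3(s-x)/4} {\bf 1}_{\{x>0\}} \sup_{[0,x]} u.
\end{equation}
For a large enough constant $C_0$, this shows that $U = \sup_{[-s, s - C_0]} u$ satisfies $U \le Cs + U/2$. On $[s - C_0, s]$ we have $u \le e^{C_0} U$, because $\Lambda$ is decreasing. Thus $u \le Cs$ on $[-s,s]$, and (\ref{uS}) follows from (\ref{uS0}).
\end{proof}

\subsection{The width of the strip}

\begin{Lemma}\label{width}
We have $\sigma = \pi/(2\omega) + 1/6 + o(1)$.
\end{Lemma}

\begin{proof}
We first claim that $s \le 3\pi/(4\omega)$. Otherwise the point $x = 9\pi/(8\omega) - \sigma$ lies in $[-s, s/2 + C]$. At this point the right-hand side of (\ref{uS}) is bounded, whereas $v(x) = -(a/\omega) \sin(\pi/8)$ tends to $-\infty$. This contradicts $u > 0$.

Next we expand the equality in Lemma \ref{conserve}. Using (\ref{Nbd}), we get
$$\Lambda(0)^2 - t \int_{-1}^0 \Lambda(y) \Lambda(-1-y) \, dy = O\big( \Lambda(-1)^3 \big) = O\big( s^3 e^{-3\alpha s} \big).$$
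Multiply by $e^{2 \alpha s}$, and recall that $te^\alpha = \omega/\sin \omega$. By Proposition \ref{sine}, replacing $u$ by $v$ then costs $O(s e^{-s/2})$. Since $s \to \infty$,
\begin{equation}\label{quad}
v(0)^2 - \frac{\omega}{\sin \omega} \int_{-1}^0 v(y) v(-1-y) \, dy \to 0.
\end{equation}
We have
$$v(0)^2 = \frac{a^2}{2\omega^2} (1 - \cos 2\omega\sigma), \qquad v(y) v(-1-y) = \frac{a^2}{2 \omega^2} \big( \cos (\omega(2y+1)) - \cos (\omega(2 \sigma - 1)) \big),$$
and $\int_{-1}^0 \cos(\omega(2y+1)) \, dy = (\sin \omega)/\omega$. The left-hand side of (\ref{quad}) is therefore
$$\frac{a^2}{2\omega^2} \big( \omega \sin 2\omega\sigma - (1 - \alpha) \cos 2\omega\sigma \big) = \frac{a^2 |1-z|}{2 \omega^2} \sin(2 \omega \sigma - \varphi),$$
where $\varphi = \arctan((1-\alpha)/\omega) = \omega/3 + O(\omega^3)$. Because $|1-z| \ge \omega$, we conclude that $\sin(2\omega\sigma - \varphi) = o(\omega)$. The angle $2\omega\sigma - \varphi$ is at most $3\pi/2 + o(1)$ by the claim, and its ratio to $\omega$ tends to $+\infty$. It must then equal $\pi + o(\omega)$, which is the result.
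\end{proof}

\subsection{The lower edge and the value of $\rho$}

\begin{Lemma}\label{wave}
Exactly one pair $(\Psi, A)$, with $\Psi > 0$ and $A > 0$, satisfies (\ref{waveeq}). Moreover, $a e^{\alpha(\sigma - s)} \to A$.
\end{Lemma}

\begin{proof}
We begin with uniqueness. Let $(\Psi_1, A_1)$ and $(\Psi_2, A_2)$ be two such pairs. Put $h = \log(A_2/A_1)$ and $\Psi_3(x) = \Psi_2(x+h)$, so that $e^x \Psi_3(x) = A_1(x + h) + o(1)$ as $x \to \infty$. The functions $\Psi_i$ are Lipschitz, so $V(x) = e^x |\Psi_1(x) - \Psi_3(x)|$ is bounded on $\R$. Let $q = \exp(-\min\{\Psi_1, \Psi_3\})$. By (\ref{waveeq}),
$$V(x) \le \int_{x-1}^\infty e^{-(y - x + 1)} q(y) V(y) \, dy.$$
Let $(B_j)$ be the random walk from $x$ whose steps are standard exponential variables minus one. Iterating gives $V(x) \le \|V\|_\infty \E[q(B_1) \cdots q(B_k)]$ for every $k$. The walk is centred, so it visits $(-\infty, 0]$ infinitely often, and there $q \le q(0) < 1$. Hence $V = 0$. This forces $h = 0$, and then $\Psi_1 = \Psi_2$.

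Now let $\Psi_t(x) = \Lambda(x - \sigma)$ and $A_t = a e^{\alpha(\sigma - s)}$. By Proposition \ref{sine}, $1/C \le A_t \le C$, and
$$e^{\alpha x} \Psi_t(x) = \frac{A_t}{\omega} \sin \omega x + O(e^{-x/2}), \qquad C \le x \le \sigma.$$
The functions $\Psi_t$ are uniformly Lipschitz. Every subsequence therefore has a further subsequence along which $A_t \to A>0$ and $\Psi_t \to \Psi$ locally uniformly, with $e^x \Psi(x) = Ax + O(e^{-x/2})$ as $x \to \infty$. For fixed $x$ we have $\Lambda(\sigma - x) \to 0$, so (\ref{cav}) gives $F(x - \sigma) \to 1 - e^{-\Psi(x)}$. Passing to the limit in $\Psi_t'(x) = -t F(x - 1 - \sigma)$ and integrating from $+\infty$, we obtain (\ref{waveeq}). By uniqueness, the whole sequence converges.

Finally, sequences of solutions with $\rho \to 0$ do exist, by Proposition \ref{infiniteM} and (\ref{rhosmall}) below, whose proof does not use this section. This proves the existence of $(\Psi, A)$.
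\end{proof}

\begin{Prop}\label{rhoasym}
We have
$$\rho \sim \frac{e^{-1/3} A^2}{4 \pi^2} \, L(t)^3 e^{-L(t)}.$$
\end{Prop}

\begin{proof}
Write $L = L(t)$. By (\ref{omega}) and Lemma \ref{width}, we have $2 \alpha \sigma = L + 1/3 + o(1)$ and $s = L/2 + O(1)$. The integrand in (\ref{rho}) is symmetric about $-1/2$. By (\ref{Lam}), the contribution of $|y + 1/2| \ge s - 1$ is at most $C \Lambda(s-1) \le C L e^{-L}$, which is negligible. For the remaining $y$, Proposition \ref{sine} gives
$$F(y) F(-1-y) \le \Lambda(y) \Lambda(-1-y) \le C L^2 e^{-L}.$$
Let $y = Lx$, with $x \in (-1/2, 1/2)$ fixed. Then $\Lambda(-|y|-1) \to 0$ by Lemma \ref{crude}, so by (\ref{FL}) we may replace $F$ by $\Lambda$. Proposition \ref{sine} and Lemma \ref{wave} yield
$$F(y) F(-1-y) \sim e^{\alpha} e^{-2 \alpha \sigma} \frac{A^2}{\omega^2} \cos^2 (\pi x) \sim e \cdot e^{-L - 1/3} \, \frac{A^2 L^2}{\pi^2} \cos^2(\pi x).$$
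The result follows by dominated convergence, since $\int_{-1/2}^{1/2} \cos^2(\pi x) \, dx = 1/2$ and $t \to 1/e$.
\end{proof}

\section{Proofs of main results}\label{proofsec}

It remains to pass from admissible sets to a single path of prescribed length. We need one lemma that joins components and another that interpolates between lengths. The first follows a familiar pattern; compare \cite{aks, frieze}.

We use the following fact from \cite{bks}. \emph{If a finite directed graph has an arc from $U$ to $V$ whenever $U$ and $V$ are disjoint sets of $k$ vertices, then it has a directed path that misses at most $2k$ vertices.} Indeed, at some moment of a depth-first search the finished and the unvisited vertices are equally numerous. No arc leads from the former to the latter, and the remaining vertices form a path.

We also use a union bound. For $\varepsilon>0$, with probability at least $1 - 4^n e^{-2n}$,
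\begin{equation}\label{expand}
\mbox{any two disjoint sets of at least $\varepsilon n$ vertices are joined by an edge of weight at most $2/\varepsilon^2$.}
\end{equation}

\begin{Lemma}\label{join}
Let $\gamma, W > 0$. There exists $\zeta > 0$ such that the following holds with high probability. For every admissible $H$ with $w(H) \le Wn$ and $d(H) \le \zeta n$, there is a path with at least $|H| - 7 \gamma n$ edges and weight at most $w(H) + \gamma n$.
\end{Lemma}

\begin{proof}
We may assume that $1/\gamma$ is an integer larger than $2$ and that (\ref{expand}) holds with $\varepsilon = \gamma^2$. Let $K = 2/\gamma^4$, $\ell = K/\gamma$, and $\zeta = \gamma/\ell$. The expected number of cycles in $K_n$ with at most $1/\zeta$ edges, all of weight at most $\log n$, is $O((\log n)^{1/\zeta})$. Also, $H$ has at most $Wn/\log n$ heavier edges. So with high probability every $H$ as in the statement has $o(n)$ cycles of length at most $1/\zeta$. It has at most $\zeta n$ longer cycles and at most $\zeta n/2$ paths, and hence at most $2 \zeta n$ nontrivial components.

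Cut these components into disjoint blocks of $\ell$ consecutive vertices, leaving out at most $2 \zeta \ell n = 2\gamma n$ vertices. The first $\gamma \ell$ vertices of a block form its head, and the last $\gamma \ell$ form its tail. Draw an arc from one block to another if an edge of weight at most $K$ joins the tail of the first to the head of the second. By (\ref{expand}), the fact above applies with $k = \lceil \gamma n/\ell \rceil$, so some directed path visits all but $2k$ blocks. Follow it in $K_n$, entering each block in its head and leaving from its tail. Of the vertices covered by $H$, we lose at most $2\gamma n$ outside the blocks, $2k\ell$ in missed blocks, and $2 \gamma n$ in heads and tails. The new edges weigh at most $Kn/\ell = \gamma n$ in total.
\end{proof}

The next proof uses a pairing of edges that is standard in canonical path arguments; see \cite{mcq}.

\begin{Lemma}\label{mix}
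Fix $\zeta, K > 0$ and $p \in [0,1]$. Let $H_1$ and $H_2$ be admissible sets with $d(H_i) \le \zeta n$ and with all weights at most $K$. If $n$ is large enough, there is an admissible $H$ with $d(H) \le 12 \zeta n$ such that
$$|H| \ge (1-p)|H_1| + p|H_2| - 13 \zeta n, \qquad w(H) \le (1-p) w(H_1) + p w(H_2) + \zeta n.$$
\end{Lemma}

\begin{proof}
Consider a vertex whose degree is $0$ or $2$ in both $H_1$ and $H_2$. It meets zero, two, or four edges of $H_1 \triangle H_2$. If there are two, pair them. If there are four, form two pairs, each with one edge from each $H_i$. To \emph{switch} an edge is to change its status from that in $H_1$ to that in $H_2$. Starting from $H_1$ and switching any of the pairs at this vertex leaves its degree in $\{0,2\}$.

The pairs organize the at most $2n$ edges of $H_1 \triangle H_2$ into open and closed trails. Let $\ell = \lceil 4/\zeta \rceil$. By breaking at most $4n/\ell \le \zeta n$ pairs, we can cut the trails into pieces of at most $\ell$ edges. Switch each piece independently with probability $p$. By Chebyshev's inequality, for some outcome both the size and the weight are within $\zeta n$ of their means. At most $3 \zeta n$ vertices now have a degree outside $\{0,2\}$, and all degrees are at most four. Deleting the edges at these vertices gives $H$.
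\end{proof}

\begin{proof}[Proof of Theorem \ref{cost}]
Fix $\theta \in (0,1)$. A path is admissible and has two vertices of degree one, so $W_n(\theta) \ge t \lceil \theta n \rceil - 2M - \Phi_{n,M}(t)$. Letting $n \to \infty$, then $M \to \infty$, and optimizing over $t$, we see that for each $\gamma>0$ we have $W_n(\theta)/n \ge c(\theta) - \gamma$ with high probability, provided $c(\theta)$ is finite.

To see that it is finite, let $\theta' \in (\theta, 1)$. By (\ref{expand}) and the fact about directed graphs, with high probability there is a path with at least $\theta' n$ edges, all of weight at most some constant $K$. Hence $\Phi(t) \ge \theta'(t - K)$ for $t \ge K$. It follows that the supremum defining $c(\theta)$ is attained at some $t$, and $\theta$ is a subgradient of $\Phi$ there.

We turn to the upper bound. Fix a small $\gamma > 0$. Choose points $t_1 < t < t_2$, within $\gamma$ of $t$, at which $\Phi$ is differentiable, and let $\theta_i = \Phi'(t_i)$. Then $\theta = (1-p) \theta_1 + p \theta_2$ for some $p \in [0,1]$. Let $H_i$ attain $\Phi_{n,M}(t_i)$. Subgradients of convergent convex functions converge at points where the limit is differentiable. Therefore, if $M$ is large, with high probability $\big| |H_i|/n - \theta_i \big| \le \gamma$ and
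$$\frac{w(H_i)}{n} \le \frac{t_i |H_i| - \Phi_{n,M}(t_i)}{n} \le t \theta_i - \Phi(t) + C \gamma,$$
where $C$ depends only on $t$. By (\ref{maxprop}), the weights in $H_i$ are bounded, and $d(H_i)/n$ is as small as we wish when $M$ is large. Applying Lemma \ref{mix} and then Lemma \ref{join}, we obtain a path with at least $(\theta - C\gamma) n$ edges and weight at most $(c(\theta) + C \gamma) n$. The convex function $c$ is continuous on $(0,1)$, so applying this with a slightly larger $\theta$ proves that $W_n(\theta)/n \to c(\theta)$.

The expected number of paths with $k$ edges and weight at most $\lambda k$ is at most
$$n(n-1) \cdots (n-k) \, \frac{(\lambda k/n)^k}{k!} \le n e^{-k^2/2n} (e \lambda)^k.$$
Hence $c(\theta) \ge \theta e^{\theta/2 - 1}$ on $(0,1)$. The bound extends to $[0,1]$ because $c$ is nondecreasing and $c(0) = 0$. Since the slopes of $\Phi$ lie in $[0,1]$, convex duality gives
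\begin{equation}\label{dual}
\Phi(t) = \sup_{0 \le \theta \le 1} \big( t \theta - c(\theta) \big).
\end{equation}
Thus $\Phi(t) = 0$ for $t \le 1/e$. Furthermore, if $\rho$ is a subgradient of $\Phi$ at $t > 1/e$, then $\rho e^{\rho/2 - 1} \le c(\rho) = t \rho - \Phi(t) \le t \rho$, so
\begin{equation}\label{rhosmall}
\rho \le 2 \log(et).
\end{equation}
The last assertion of the theorem is Proposition \ref{infiniteM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Define
$$\delta(\lambda) = \inf_{t > \lambda} \frac{\Phi(t)}{t - \lambda} \in [0,1].$$
For $t > \lambda$, we have $(t - \lambda) D_n(\lambda) - 2M \le \Phi_{n,M}(t)$. So for each $\gamma>0$, we have $D_n(\lambda)/n \le \delta(\lambda) + \gamma$ with high probability. If $\lambda \le 1/e$, then $\delta(\lambda) = 0$ by (\ref{rhosmall}), and convergence follows.

Suppose that $\lambda > 1/e$. For $t > 1/e$, let $\rho(t)$ be the subgradient given by Proposition \ref{infiniteM}. It is positive by Lemma \ref{ratio}. Hence $\Phi(\lambda) > 0$ and $\delta(\lambda) \ge \rho(\lambda) > 0$. Write $\delta = \delta(\lambda)$. We have $\Phi(t) \ge \delta (t - \lambda)$ for all real $t$, so $c(\delta) \le \lambda \delta$. We claim that $c(\theta) < \lambda \theta$ for $0 < \theta < \delta$. If not, then because $c$ is convex and $c(0) = 0$, it equals $\lambda \theta$ on $[0,\delta]$ and is at least $\lambda \theta$ on $[\delta, 1]$. By (\ref{dual}) this gives $\Phi(\lambda) = 0$, a contradiction. The claim and Theorem \ref{cost} imply that $D_n(\lambda) \ge \theta n$ with high probability for each $\theta<\delta$. Therefore $D_n(\lambda)/n \to \delta(\lambda)$ in probability.

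It remains to prove (\ref{maineq}). By (\ref{rhosmall}), $\rho(t) \to 0$ as $t \downarrow 1/e$, so Proposition \ref{rhoasym} applies. Let $C_1 = e^{-1/3} A^2/(4\pi^2)$. Since $L'(t) = -e L(t)^3/\pi^2$, integrating the subgradient from $1/e$ gives
$$\Phi(t) \sim C_1 \frac{\pi^2}{e} e^{-L(t)}, \qquad t \downarrow 1/e.$$
Let $L = L(\lambda)$ and $t = \lambda + \pi^2 h/(e L^3)$. As $\lambda \downarrow 1/e$, uniformly for $h \in [1/2, 2]$, we have $L(t) = L - h + o(1)$ and
$$\frac{\Phi(t)}{t - \lambda} \sim C_1 L^3 e^{-L} \, \frac{e^h}{h}.$$
Because $\Phi$ is convex, the sublevel sets of the left-hand side, as a function of $t>\lambda$, are intervals. The function $e^h/h$ has a strict minimum, equal to $e$, at $h = 1$. For $\lambda$ close to $1/e$, the infimum over $t > \lambda$ is therefore attained with $h \in [1/2,2]$. We conclude that $\delta(\lambda) \sim e C_1 L^3 e^{-L}$, which is (\ref{maineq}).
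\end{proof}

\begin{thebibliography}{99}

\bibitem{aks} M. Ajtai, J. Koml\'os, and E. Szemer\'edi (1981). The longest path in a random graph. {\it Combinatorica} {\bf 1}, 1--12.

\bibitem{ald98} D. Aldous (1998). On the critical value for ``percolation'' of minimum-weight trees in the mean-field distance model. {\it Combin. Probab. Comput.} {\bf 7}, 1--10.

\bibitem{ald05} D. Aldous (2005). Percolation-like scaling exponents for minimal paths and trees in the stochastic mean field model. {\it Proc. R. Soc. A} {\bf 461}, 825--838.

\bibitem{bgknt} M. Bayati, D. Gamarnik, D. Katz, C. Nair, and P. Tetali (2007). Simple deterministic approximation algorithms for counting matchings. {\it Proc. 39th ACM Symposium on Theory of Computing}.

\bibitem{bks} I. Ben-Eliezer, M. Krivelevich, and B. Sudakov (2012). Long cycles in subgraphs of (pseudo)random directed graphs. {\it J. Graph Theory} {\bf 70}.

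\bibitem{bbs} J. Berestycki, N. Berestycki, and J. Schweinsberg (2012). Critical branching Brownian motion with absorption: survival probability. arXiv:1212.3821.

\bibitem{bd} \'E. Brunet and B. Derrida (1997). Shift in the velocity of a front due to a cutoff. {\it Phys. Rev. E} {\bf 56}, 2597--2604.

\bibitem{ding} J. Ding (2013). Scaling window for mean-field percolation of averages. {\it Ann. Probab.} {\bf 41}, 4407--4427.

\bibitem{dg} J. Ding and S. Goswami (2015). Percolation of averages in the stochastic mean field model: the near-supercritical regime. {\it Electron. J. Probab.} {\bf 20}.

\bibitem{dsw} J. Ding, N. Sun, and D. B. Wilson. Supercritical minimum mean-weight cycles. Preprint, 2015.

\bibitem{dwxy} J. Ding, Y. Wu, J. Xu, and D. Yang (2023). The planted matching problem: sharp threshold and infinite-order phase transition. {\it Probab. Theory Related Fields}. arXiv:2103.09383.

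\bibitem{frieze} A. Frieze (2004). On random symmetric travelling salesman problems. {\it Math. Oper. Res.} {\bf 29}, 878--890.

\bibitem{gl} I. Gy\H{o}ri and G. Ladas (1991). {\it Oscillation Theory of Delay Differential Equations}. Oxford University Press.

\bibitem{kesten} H. Kesten (1978). Branching Brownian motion with absorption. {\it Stochastic Process. Appl.} {\bf 7}, 9--47.

\bibitem{ms} E. Marinari and G. Semerjian (2006). On the number of circuits in random graphs. {\it J. Stat. Mech.}, P06019.

\bibitem{mw} C. Mathieu and D. B. Wilson (2013). The min mean-weight cycle in a random network. {\it Combin. Probab. Comput.} {\bf 22}.

\bibitem{mcq} C. McQuillan (2013). Approximating Holant problems by winding. Preprint.

\bibitem{ssz} G. Semerjian, G. Sicuro, and L. Zdeborov\'a (2020). Recovery thresholds in the sparse planted matching problem. arXiv:2005.11274.

\bibitem{shk} J. Shkrob (2026). Free energy of the bipartite random assignment problem. arXiv:2611.30801.

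\bibitem{was10} J. W\"astlund (2010). The mean field traveling salesman and related problems. {\it Acta Math.} {\bf 204}, 91--150.

\bibitem{was12} J. W\"astlund (2012). Replica symmetry of the minimum matching. {\it Ann. of Math.} {\bf 175}, 1061--1091.

\end{thebibliography}

\end{document}
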